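\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\q}{\hat q}
\newcommand{\p}{\hat p}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Hole}{\mathcal{H}}
\newcommand{\Dif}{\mathcal{D}}
\newcommand{\K}{\mathsf{K}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\title{Semiclassical measures of the Balazs--Voros baker's map:\\ entropy and a Lebesgue component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the eigenvectors of the $D$-baker's map in its standard quantizations, due to Balazs--Voros and Saraceno. We prove that every semiclassical measure is invariant and has entropy at least $\frac12\log D$. This is the Anantharaman--Nonnenmacher bound, which was known for the Walsh quantization of the map, where there is no diffraction. Furthermore, along an explicit set of dimensions of density one, every semiclassical measure dominates $\frac23$ times the Lebesgue measure, so its entropy is at least $\frac23\log D$. Both results rest on a time averaged Egorov theorem, which holds in operator norm up to the Ehrenfest time and needs no cutoff at the discontinuities. Its proof shows that diffraction cannot trap a state near the singular fixed point of the map.
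\end{abstract}

\section*{Introduction}

The purpose of this paper is to limit how strongly the eigenvectors of the quantum baker's map can localize. This map, introduced by Balazs and Voros \cite{BV} and modified by Saraceno \cite{Sa}, is one of the basic models of quantum chaos. It is an explicit $N\times N$ unitary matrix built from discrete Fourier transforms, and its classical limit is a Bernoulli shift. The classical map is, however, discontinuous, and this has kept the model outside the theory available for smooth hyperbolic systems.

Localization is described by \emph{semiclassical measures}, the limits of the phase space distributions of eigenvectors. On negatively curved manifolds, the quantum unique ergodicity conjecture \cite{RS} predicts that the Liouville measure is the only such limit. Anantharaman \cite{An} proved that all limits have positive entropy. Anantharaman and Nonnenmacher \cite{ANwalsh} conjectured that for Weyl quantized Anosov systems the entropy is at least half the average logarithm of the unstable Jacobian. This was proved in constant curvature in \cite{ANhalf} and for surfaces in \cite{Ri}; see \cite{Br,Gu,No} for versions concerning smooth torus maps and interval maps. For cat maps the factor $\frac12$ is attained along a sparse sequence of dimensions \cite{FND}, and the atomic part of a limit never outweighs its Lebesgue part \cite{FN}. Along a set of dimensions of density one, all eigenvectors of a cat map equidistribute \cite{KR}. The proof of this uses an Egorov theorem that is exact for all times.

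Much less is known for the baker's map. De Bi\`evre and Degli Esposti \cite{DD} and Degli Esposti, Nonnenmacher and Winn \cite{DNW} proved quantum ergodicity, which Shou \cite{Sh} refined to shrinking spectral windows. These results concern most eigenvectors. They discard a neighborhood of the discontinuities, and an exceptional eigenvector could live in the discarded set. The work closest to ours is \cite{ANwalsh}, where the bound $\frac12\log D$ is proved after the Fourier transform is replaced by the Walsh transform. That replacement removes diffraction, and the resulting model has purely singular semiclassical measures. For the original matrices, to our knowledge, it was not known whether a sequence of eigenvectors can concentrate entirely at a point.

The natural candidate for such a point is the origin, a fixed point at which two discontinuity lines cross. A state near the origin is cut sharply in position and in momentum at every step, for up to $\log_DN$ steps. The origin produces anomalous terms of order $\log N$ in the traces of the propagator \cite{SV}. Numerically, one also sees eigenvectors that are strongly scarred there, and others that appear multifractal \cite{ML}.

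We prove the bound $\frac12\log D$ for all semiclassical measures. For almost all dimensions we go beyond it and show that two thirds of the mass is equidistributed. The main step is to show that the origin is not a trap. We magnify the momenta of size $O(1/N)$, obtain a limit operator independent of $N$, and prove that it has no eigenvector. We also prove that mass leaving the vicinity of the origin cannot pass through the same exit again for a long time. Magnification at a singular fixed point and a delay after the exit are used for classical interval maps by B\'alint and Kom\'alovics \cite{BK}; we need no result from that paper. Finally, we bound all diffraction errors by the mass that is entering or leaving.

Section \ref{sec:ass} describes the model and Section \ref{sec:res} states three theorems. Section \ref{sec:tools} contains the estimates on occupation times. The theorems are proved in Sections \ref{sec:p1}, \ref{sec:p2} and \ref{sec:p3}. Section \ref{sec:ex} gives examples, and Section \ref{sec:con} lists two questions that we leave open.

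We write $\T=\R/\Z$, identified with $[0,1)$, and $e(t)=e^{2\pi it}$. For $p\in\T$, $|p|$ is the distance from $p$ to $0$. The relation $f\ll g$ means $|f|\le Cg$. Unless indicated by a subscript, constants depend only on the model and on the observables under discussion. Norms without a subscript are $\ell^2$ norms or the associated operator norms, and inner products are linear in the first variable.

\section{Assumptions}\label{sec:ass}

\subsection*{The classical map}

\begin{enumerate}[label=(A\arabic*),start=0]
\item\label{A0} We fix an integer $D\ge2$. The baker's map is the bijection of $\T^2$ given by
\[
b(q,p)=\Big(Dq-a,\ \frac{p+a}{D}\Big),\qquad a=\lfloor Dq\rfloor .
\]
\end{enumerate}
Let $\tau(q)=Dq \bmod 1$. The coordinate $q$ semiconjugates $b$ to $\tau$, and the coordinate $p$ semiconjugates $b^{-1}$ to $\tau$. The Lebesgue measure is ergodic for $b$ and has the maximal entropy $\log D$.

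\subsection*{The quantization}

Fix $\theta\in[0,1)$ and index the coordinates of $\C^N$ by $0\le x<N$. The positions, momenta and plane waves are
\[
q_x=\frac{x+\theta}{N},\qquad p_n=\frac{n+\theta}{N},\qquad u_n(x)=N^{-1/2}e\big((n+\theta)q_x\big),\quad n\in\Z .
\]
Note that $u_{n+N}=e(\theta)u_n$. The Fourier transform is $(F_N\varphi)(n)=\ip{\varphi}{u_n}$, $0\le n<N$. For functions $g,h$ on $\T$, the operator $g(\q)$ is multiplication by $g(q_x)$, and $h(\p)u_n=h(p_n)u_n$.

\begin{enumerate}[label=(A\arabic*),start=1]
\item\label{A1} The dimension is $N=DM$ with $M$ an integer, and the quantum baker's map is
\[
B=B_N=F_N^{-1}\operatorname{diag}(F_M,\dots,F_M).
\]
\item\label{A2} Along a sequence $N\to\infty$ we are given unit eigenvectors $\psi=\psi_N$ of $B_N$, and $\mu$ is a probability measure on $\T^2$ such that
\[
\ip{g(\q)h(\p)\psi}{\psi}\to\int g(q)h(p)\,d\mu\qquad\text{for all }g,h\in C(\T).
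\]
\end{enumerate}
The choice $\theta=0$ gives the map of \cite{BV}, and $\theta=\frac12$ gives that of \cite{Sa}. A measure as in \ref{A2} is a \emph{semiclassical measure}. Since $\|[g(\q),h(\p)]\|\to0$, this agrees with the usual definition by Weyl quantization, and every sequence of eigenvectors has a subsequence satisfying \ref{A2}. Throughout,
\[
k=\lfloor\log_DN\rfloor
\]
denotes the \emph{Ehrenfest time}.

\section{Results}\label{sec:res}

\subsection{Evolution up to the Ehrenfest time}

Our first result concerns all states, including those concentrated on the discontinuities.

\begin{theorem}\label{th:egorov}
Assume \ref{A0} and \ref{A1}. For every $g\in C(\T)$, as $N\to\infty$,
\begin{align*}
\max_{L\le k}\Big\|\sum_{t=0}^{L-1}\big(B^{-t}g(\q)B^{t}-g(D^t\q)\big)\Big\|&=o(k),\\
\max_{L\le k}\Big\|\sum_{t=0}^{L-1}\big(B^{t}g(\p)B^{-t}-g(D^t\p)\big)\Big\|&=o(k).
\end{align*}
\end{theorem}

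\begin{remark}
The individual terms are not small. The operators $B^{-1}e(\q)B$ and $e(D\q)$ send $B^{-1}u_{M-1}$ to orthogonal vectors, so their difference has norm at least $\sqrt2$ for every $N$.
\end{remark}

\subsection{Entropy}

Let $h_{KS}$ denote the Kolmogorov--Sinai entropy.

\begin{theorem}\label{th:entropy}
If \ref{A0}--\ref{A2} hold, then $\mu$ is $b$-invariant and
\[
h_{KS}(\mu,b)\ge\tfrac12\log D .
\]
\end{theorem}

\begin{remark}
Entropy is affine and at most $\log D$. Hence all periodic orbits together, the origin included, carry at most half of the mass of $\mu$.
\end{remark}

\subsection{The Lebesgue component}

A stronger conclusion holds if the first $k$ significant digits of $1/N$ in base $D$ are asymptotically normal.

\begin{enumerate}[label=(A\arabic*),start=3]
\item\label{A3} Along the sequence of dimensions, $\frac1k\sum_{t=k}^{2k-1}\delta_{D^t/N \bmod 1}$ converges weakly to the Lebesgue measure on $\T$.
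\end{enumerate}

\begin{theorem}\label{th:leb}
If \ref{A0}--\ref{A3} hold, then
\[
\mu\ge\tfrac23\Leb,\qquad\text{and in particular}\qquad h_{KS}(\mu,b)\ge\tfrac23\log D .
\]
Condition \ref{A3} holds along a set of dimensions that has density one among the multiples of $D$.
\end{theorem}

\begin{remark}
Condition \ref{A3} restricts only the dimension. In the dimensions that it admits, no eigenvector is excluded.
\end{remark}

\section{The tools}\label{sec:tools}

\subsection{Exact identities}

For $0\le a<D$, let $R_a:\C^N\to\C^M$ be the restriction $(R_a\varphi)(x)=\varphi(aM+x)$. Objects on $\C^M$ carry the index $M$. The definition of $B$ says that
\begin{equation}\label{eq:def}
B^{-1}u_{aM+n}=R_a^*u_n^M,\qquad 0\le n<M .
\end{equation}
For a function $f$ on $\T$, let $f^{[a]}$ be equal to $f\circ\tau$ on $[a/D,(a+1)/D)$ and to zero elsewhere. By \eqref{eq:def},
\begin{equation}\label{eq:block}
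B^{-1}h^{[a]}(\p)B=R_a^*h(\p_M)R_a,\qquad R_a\,g(D\q)=g(\q_M)R_a .
\end{equation}
The operator $E_l=e(l\q)$ sends $u_n$ to $u_{n+l}$. Hence \eqref{eq:def} also gives
\begin{equation}\label{eq:shift}
B^{-1}E_lu_n=E_{Dl}B^{-1}u_n\qquad\text{if }\dist(p_n,D^{-1}\Z)>|l|/N .
\end{equation}
The operator $T_z=e(-z\p)$ is the translation $\varphi\mapsto\varphi(\cdot-z)$, with the convention $\varphi(x+N)=e(\theta)\varphi(x)$. If $h(p)=\sum_{z\in\Z}\kappa(z)e(-zp)$ with $\kappa$ summable, then $h(\p)=\sum_z\kappa(z)T_z$ has the matrix
\begin{equation}\label{eq:kernel}
h(\p)(x,y)=\sum_{l\in\Z}e(-l\theta)\,\kappa(x-y+lN).
\end{equation}
Finally, let $J\varphi=\overline{F_N\varphi}$. Since $F_N$ and $F_M$ are symmetric and unitary, $J$ is an antiunitary involution and
\begin{equation}\label{eq:rev}
JBJ=B^{-1},\qquad Jg(\q)J=\bar g(\p).
\end{equation}

\subsection{Occupation times and the holes}

\begin{definition}
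The \emph{occupation} of an orthogonal projection $P$ on $\C^N$ is
\[
\omega(P)=\Big\|\frac1{k+1}\sum_{t=0}^kB^{-t}PB^t\Big\| .
\]
\end{definition}

Thus $\sum_{t=0}^k\|PB^t\varphi\|^2\le(k+1)\omega(P)$ for unit vectors $\varphi$, and $\|P\psi\|^2\le\omega(P)$ for unit eigenvectors $\psi$. By \eqref{eq:rev}, $\omega(JPJ)=\omega(P)$. Put $P_t=B^{-t}PB^t$. The norm of $\sum_{t<r}P_t$ equals that of the block matrix $(P_sP_t)_{s,t<r}$. Applying Schur's test and covering $[0,k]$ by intervals of length $r$, we get
\begin{equation}\label{eq:occ}
\omega(P)\le\frac2r\Big(1+2\sum_{t=1}^{r-1}\|PB^tP\|\Big),\qquad 1\le r\le k+1 .
\end{equation}

Let $\Gamma=\{1/D,\dots,(D-1)/D\}$ and let $\Gamma_\eta$ be its closed $\eta$-neighborhood. We use the projections
\[
X_\eta=1_{\Gamma_\eta}(\p),\qquad Y_\eta=1_{\Gamma_\eta}(\q),\qquad Z_\Lambda=1_{\{|p|\le\Lambda/N\}}(\p).
\]
A classical orbit starts a long approach to the origin with $q$ near $\Gamma$, and it finishes its departure with $p$ near $\Gamma$. We therefore call $Y_\eta$ and $X_\eta$ the \emph{holes}.

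\begin{lemma}\label{lem:holes}
There is an $\eta_*>0$ such that for $1/N\le\eta\le\eta_*$,
\[
\omega(X_\eta)=\omega(Y_\eta)\ll(\log(1/\eta))^{-3/4}.
\]
\end{lemma}

\begin{proof}
The equality follows from \eqref{eq:rev}. Put $\ell=\log(1/\eta)$. Summing a geometric series gives
\[
|B(x,aM+y)|\ll\big(1+\dist(x-Dy,N\Z)\big)^{-1},\qquad 0\le y<M .
\]
In each row, every value of this distance occurs at most $2D$ times. Splitting the row at distance $1/\eta$ and using Cauchy--Schwarz on the far part, we obtain
\[
\|B\varphi\|_\infty\ll\ell\|\varphi\|_\infty+\eta^{1/2}\|\varphi\| .
\]
A unit vector $\varphi$ in the range of $X_\eta$ is a combination of $O(\eta N)$ plane waves, so $\|\varphi\|_\infty\ll\eta^{1/2}$. By induction, $\|B^j\varphi\|_\infty\le(C\ell)^{j+1}\eta^{1/2}$.

By \eqref{eq:block}, $B^{-1}T_{Dz}B=\sum_aR_a^*T_z^MR_a$. For $z\ge1$ this agrees with $T_z$ on vectors that vanish on the last $z$ sites of each block. Hence, for every vector $w$,
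\[
\|(T_{Dz}B-BT_z)w\|\le2\sqrt{Dz}\,\|w\|_\infty .
\]
We apply this to each term of
\[
T_{D^t}B^t-B^tT_1=\sum_{j=0}^{t-1}B^{t-1-j}(T_{D^{j+1}}B-BT_{D^j})B^j
\]
and get $\|(T_{D^t}B^t-B^tT_1)X_\eta\|\le(C\ell)^t\eta^{1/2}$, with a larger $C$. For $t\ge1$ we have $\|X_\eta(T_{D^t}-1)\|\le2\pi D^t\eta$. On the range of $X_\eta$, the operator $1-T_1$ has a uniformly bounded inverse. Therefore
\[
\|X_\eta B^tX_\eta\|\le(C\ell)^t\eta^{1/2},\qquad t\ge1 .
\]
For small $\eta$, the sum of these bounds over $t\le r=\lfloor\ell^{3/4}\rfloor$ is at most $1$, and $r\le k$. Now use \eqref{eq:occ}.
\end{proof}

\subsection{The magnified map}

We next look at momenta of size $O(1/N)$. The functions $e_n(q)=e((n+\theta)q)$, $n\in\Z$, form an orthonormal basis of $L^2(0,1)$. Write $f=f_++f_-$, where $f_+$ contains the terms with $n\ge0$ and $f_-$ those with $n<0$. Define an isometry of $L^2(0,1)$ by
\[
(Vf)(q)=\begin{cases}
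\sqrt D\,f_+(Dq),&0<q<1/D,\\
\sqrt D\,f_-(Dq-D+1),&1-1/D<q<1,\\
0,&\text{otherwise.}
\end{cases}
\]

\begin{lemma}\label{lem:V}
The isometry $V$ has no eigenvalues.
\end{lemma}

\begin{proof}
Let $Vf=\lambda f$ with $|\lambda|=1$. The series of $f_-$ extends it to $\R$, with $f_-(q+1)=e(\theta)f_-(q)$, and holomorphically to the lower half-plane. For some $c$ with $|c|=1$,
\begin{equation}\label{eq:eig}
f(q)=\bar\lambda\sqrt D\,f_+(Dq)\ \text{ on }(0,1/D),\qquad f(q)=c\sqrt D\,f_-(Dq)\ \text{ on }(1-1/D,1).
\end{equation}
We will show that the second identity holds on all of $(0,1)$. Comparison with the first then gives $\bar\lambda f_+=cf_-$, and $f=0$ follows by orthogonality.

Put $f_\pm^j(q)=\lambda^jD^{-j/2}f_\pm(D^{-j}q)$. The first identity in \eqref{eq:eig} gives $f_+^{j-1}=f_+^j+f_-^j$ on $(0,1)$ for $j\ge1$. Thus, on $(0,1)$,
\[
G(q):=\frac{f(q)-c\sqrt Df_-(Dq)}{q-i}=W_j(q)+\frac{f_+^j(q)}{q-i},
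\qquad
W_j(q):=\frac{\sum_{l=0}^jf_-^l(q)-c\sqrt Df_-(Dq)}{q-i}.
\]
We have
\[
\int_\R\frac{|f_-^l(q)|^2}{1+q^2}\,dq=\int_\R\frac{|f_-(q)|^2}{1+D^{2l}q^2}\,dq\ll\|f\|_{L^2(0,1)}^2 .
\]
Since $f_-$ has only negative frequencies, $W_j$ belongs to the Hardy space $H^2$ of the lower half-plane, with norm $O(j+1)$.

Fix $\Omega=(\delta,1)$ with $0<\delta<1/D$; constants may now depend on $\delta$ and $f$. The intervals $D^{-j}\Omega$ have bounded overlap, so $\sum_j\|f_+^j\|_{L^2(\Omega)}^2<\infty$. For each $s$ we can therefore choose $j\in[2^s,2^{s+1})$ so that $G_s=W_j$ satisfies
\[
\|G_s\|_{H^2}\ll2^s,\qquad\|G_s-G\|_{L^2(\Omega)}\ll2^{-s/2}.
\]
We now argue as in the two constants theorem. Let $\Phi$ be holomorphic in the lower half-plane, with $-\log|\Phi|$ equal to the harmonic measure of $\R\setminus\Omega$. Estimating on $\Omega$ and on its complement, we get $\|\Phi^{2s}(G_{s+1}-G_s)\|_{H^2}\ll2^{-s/2}$. Let $\Omega'\subset\Omega$ be a compact interval whose interior meets $(1-1/D,1)$. As $y\downarrow0$, $|\Phi(q-iy)|\to1$ uniformly on $\Omega'$. Hence for some $y_0>0$,
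\[
\sup_{0\le y\le y_0}\|(G_{s+1}-G_s)(\cdot-iy)\|_{L^2(\Omega')}\ll2^{-s/4}.
\]
So $G_s$ converges, on the rectangle of height $y_0$ below $\Omega'$, to a holomorphic function with $L^2$ boundary value $G$ on $\Omega'$. By \eqref{eq:eig}, $G$ vanishes on a subinterval of $\Omega'$. By Morera's theorem the limit extends holomorphically by zero across this subinterval, so it vanishes identically. Thus $G=0$ on $\Omega'$, and such intervals exhaust $(0,1)$.
\end{proof}

\begin{lemma}\label{lem:low}
For every fixed $\Lambda$, $\omega(Z_\Lambda)\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:def}, $B^{-1}u_n$ equals $R_0^*u_n^M$ for $0\le n<M$ and $R_{D-1}^*u_n^M$ for $-M\le n<0$. So for fixed $n,n'$, the number $\ip{B^{-1}u_n}{u_{n'}}$ is a Riemann sum converging to $\ip{Ve_n}{e_{n'}}$. Since $\|Ve_n\|=1$, it follows that
\[
\lim_{r\to\infty}\limsup_{N\to\infty}\Big\|B^{-1}u_n-\sum_{|n'|\le r}\ip{Ve_n}{e_{n'}}u_{n'}\Big\|=0 .
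\]
By induction, $\ip{B^{-t}u_n}{u_{n'}}\to\ip{V^te_n}{e_{n'}}$ for every $t\ge0$.

By the Wold decomposition and Lemma \ref{lem:V}, $V$ is the direct sum of a unilateral shift and a unitary operator with continuous spectrum. Wiener's theorem therefore gives $\frac1r\sum_{t<r}|\ip{V^te_n}{e_n}|\to0$. By \eqref{eq:occ}, the occupation of the projection onto $u_n$ tends to zero. Finally, $Z_\Lambda$ is the sum of these projections over a fixed finite set of $n$.
\end{proof}

\section{The proof of Theorem \ref{th:egorov}}\label{sec:p1}

By \eqref{eq:rev} it suffices to prove the first estimate. By uniform approximation and by taking adjoints, we may assume that $g(q)=e(mq)$ with $m\ge1$. Fix $\varepsilon\in(0,1)$ and a large number $\Lambda\ge m$. We first treat $L\le(1-\varepsilon)k$, and we always take $N$ large in terms of $\varepsilon$ and $\Lambda$. Put
\[
\delta=\Lambda^{-1/4},\qquad\eta=N^{-\varepsilon/2},\qquad\eta_j=\Lambda D^j/N\quad(0\le j\le L).
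\]
Note that $\eta_j\le\Lambda N^{-\varepsilon}$.

\subsection{One step of the evolution}

Fix an even function $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Define
\[
\zeta_j(p)=\zeta(|p|/\eta_j),\qquad S_j=\zeta_j(\p),\qquad\tilde S_j=\sum_aR_a^*\zeta_j(\p_M)R_a,\qquad O_j=E_{mD^j}(1-S_j).
\]
As in a paraproduct, $O_j$ applies $E_{mD^j}$ only to momenta larger than the shift. We have
\[
\zeta_{j+1}(Dp)=\zeta_j(p)+\zeta_j^\Gamma(p),\qquad\zeta_j^\Gamma(p)=\sum_{c\in\Gamma}\zeta_j(p-c).
\]
The function $1-\zeta_{j+1}(Dp)$ vanishes within distance $\eta_j\ge mD^j/N$ of $D^{-1}\Z$. By \eqref{eq:shift} and \eqref{eq:block},
\[
B^{-1}E_{mD^j}\big(1-\zeta_{j+1}(D\p)\big)B=E_{mD^{j+1}}(1-\tilde S_{j+1}),
\]
and therefore
\[
B^{-1}O_jB-O_{j+1}=E_{mD^{j+1}}(S_{j+1}-\tilde S_{j+1})+B^{-1}E_{mD^j}\zeta_j^\Gamma(\p)B .
\]
Telescoping and then summing over $t$, we obtain
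\begin{equation}\label{eq:tel}
\sum_{t=0}^{L-1}(B^{-t}O_0B^t-O_t)=\sum_{t=0}^{L-2}B^{-t}\big(\Dif_{L-1-t}+B^{-1}\Hole_{L-1-t}B\big)B^t,
\end{equation}
where the \emph{diffraction term} and the \emph{hole term} are
\[
\Dif_n=\sum_{j=1}^nE_{mD^j}(S_j-\tilde S_j),\qquad\Hole_n=\sum_{j=0}^{n-1}E_{mD^j}\zeta_j^\Gamma(\p).
\]

\subsection{The hole term}

\begin{lemma}\label{lem:lac}
For $c\in\T$ and $n\le L$ we have $\big\|\sum_{j<n}E_{mD^j}\zeta_j(\p-c)\big\|\ll_\Lambda\sqrt k$. Moreover,
\[
|\ip{\Hole_n\varphi}{\varphi}|\ll_\Lambda\sqrt k\,\|X_\eta\varphi\|^2 .
\]
\end{lemma}

\begin{proof}
Put $d_j=mD^j/N$ and split $\zeta_j(p-c)$ at $|p-c|=d_j/2$. The outer pieces are supported in the shells $d_j/2<|p-c|\le2\eta_j$, and each momentum lies in $O_\Lambda(1)$ of these shells. By Cauchy--Schwarz, their contribution has norm $O_\Lambda(\sqrt k)$. After composition with $E_{mD^j}$, the inner pieces have their ranges in the shells $d_j/2\le|p-c|\le3d_j/2$, so the same argument applies to the adjoint. The second claim follows because $\Hole_n=X_\eta\Hole_nX_\eta$.
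\end{proof}

\subsection{The diffraction term}

We will use Hilbert's inequality: a matrix whose $(i,j)$ entry, $i,j\ge0$, has modulus at most $1/(i+j+1)$ has norm at most $\pi$.

\begin{lemma}\label{lem:dif}
For $1\le n\le L$ and $\|\varphi\|\le1$,
\[
|\ip{\Dif_n\varphi}{\varphi}|\ll\delta+\|Y_\delta\varphi\|+\|X_\eta B\varphi\| .
\]
The constant is independent of $\Lambda$, $\varepsilon$, $n$ and $N$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a Hankel matrix.} The Fourier coefficients of $\zeta_j$ are $\kappa_j(z)=\eta_j\hat\zeta(\eta_jz)$, where $\hat\zeta$ is a real, even Schwartz function. Since the $\eta_j$ form a geometric progression,
\begin{equation}\label{eq:geom}
\sum_j\eta_j^{\,r}|\kappa_j(z)|\ll|z|^{-1-r}(1+\Lambda|z|/N)^{-3},\qquad z\ne0,\quad r=0,1 .
\end{equation}
Apply \eqref{eq:kernel} in dimensions $N$ and $M$. The terms $\kappa_j(x-y)$ cancel, so the matrix of $R_a\Dif_nR_{a'}^*$ is
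\[
\sum_{l\ne0}c_{a,a',l}\sum_{j=1}^ne\Big(\frac{mD^j(x+\theta)}N\Big)\kappa_j(z),\qquad z=x-y+lM,\quad0\le x,y<M,
\]
with constants $|c_{a,a',l}|\le2$. For $|l|\ge2$ we have $|z|\ge(|l|-1)M$. By \eqref{eq:geom}, these terms have total norm $O(\Lambda^{-3})$.

For $l=1$ we have $z=x+(M-y)\ge x+\theta$. For $l=-1$ we have $|z|=(M-x)+y\ge|x+\theta-M|$. The exponential is $M$-periodic in $x$, so in both cases it differs from $1$ by $O(\eta_j|z|/\Lambda)$. By \eqref{eq:geom} and Hilbert's inequality, replacing it by $1$ costs $O(1/\Lambda)$ in norm. Define
\[
K(z)=\sum_{j=1}^n\kappa_j(z),\qquad\K(x,y)=K(x+M-y),\qquad\varphi_a=R_a\varphi .
\]
Then $\|\K\|\ll1$, and hence $\|\Dif_n\|\ll1$. Up to $O(1/\Lambda)$, the number $\ip{\Dif_n\varphi}{\varphi}$ is a combination, with bounded coefficients, of the numbers $\ip{\K\varphi_{a'}}{\varphi_a}$ and their conjugates.

\emph{Step 2: reduction to the origin.} Replacing $\varphi$ by $(1-Y_\delta)\varphi$ changes $\ip{\Dif_n\varphi}{\varphi}$ and $\|X_\eta B\varphi\|$ by $O(\|Y_\delta\varphi\|)$. So we may assume that $Y_\delta\varphi=0$. Then $\varphi_a$ vanishes on $[0,\delta M]$ if $a\ne0$, and on $[(1-\delta)M,M)$ if $a\ne D-1$.

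Call $K(z)$ a \emph{far entry} if $|z|\ge\delta M/2$. By \eqref{eq:geom}, an $M\times M$ matrix whose entries are bounded in modulus by far entries has norm $O(\delta^{-4}\Lambda^{-3})=O(\delta)$. Unless $(a,a')=(0,D-1)$, only far entries contribute to $\ip{\K\varphi_{a'}}{\varphi_a}$. It remains to estimate $\ip{\K\varphi_{D-1}}{\varphi_0}$.

\emph{Step 3: a bounded symbol.} As in Toeplitz's proof of Hilbert's inequality, we extend $K$ as an odd function. Let
\[
\sigma(p)=\sum_{1\le z\le M/2}K(z)\big(e(-zp)-e(zp)\big).
\]
We claim that
\begin{equation}\label{eq:sigma}
|\sigma(p)|\ll\min\{1,\ |p|/\eta_0,\ \eta_n/|p|\}.
\end{equation}
The second bound follows from \eqref{eq:geom} and $|\sin t|\le|t|$. On $[r,\infty)$, the supremum and the total variation of $K$ are
\[
\ll\sum_{j\le n}\eta_j(1+\eta_jr)^{-2}\ll\min\{\eta_n,1/r\}.
\]
By Abel summation, the terms with $z\ge r$ contribute $O(\min\{\eta_n,1/r\}/|p|)$ to $\sigma(p)$. Taking $r=1$ gives the third bound. Taking $r=1/|p|$ gives the first, because each term with $z<r$ is $O(|p|)$.

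Let $d=\lceil\Lambda^{3/4}\rceil$ and $\chi(q)=\cos^{2d}(\pi q)$, and write $\chi$ also for $\chi(\q_M)$. This is a trigonometric polynomial of degree $d$, with $0\le\chi(q)\le e^{-d|q|^2}$ and $1-\chi(q)\ll d|q|^2$. Let $w$ be the part of $\varphi_{D-1}$ supported on $y\ge(1-\delta/2)M$. Since $\varphi_{D-1}$ vanishes on $[0,\delta M]$ and $d\delta^2\ge1/\delta$, we have $\|\chi\varphi_{D-1}-\chi w\|\ll\delta$.

If $\varphi_0(x)w(y)\ne0$, then $-M<x-y<-\delta M/2$. For such pairs, \eqref{eq:kernel} shows that $\sigma(\p_M)(x,y)$ equals $e(-\theta)\K(x,y)$ up to far entries. Only far entries act in $\K(\varphi_{D-1}-w)$. Finally, by \eqref{eq:geom} the entries of $\K(1-\chi)$ are $O(d\Lambda^{-2}/(x+M-y))$, so its norm is $O(\delta)$. These facts and $\|\sigma(\p_M)\|\ll1$ give
\begin{equation}\label{eq:main}
e(-\theta)\ip{\K\varphi_{D-1}}{\varphi_0}=\ip{\sigma(\p_M)\chi\varphi_{D-1}}{\varphi_0}+O(\delta).
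\end{equation}

\emph{Step 4: separation in momentum.} By \eqref{eq:def}, the components of $\varphi_0$ with momentum in $[-\eta,0)$ are components of $B\varphi$ with momentum within $\eta$ of $1/D$. Likewise, the components of $\varphi_{D-1}$ with momentum in $[0,\eta]$ are components of $B\varphi$ with momentum within $\eta$ of $(D-1)/D$. We delete both from the right side of \eqref{eq:main}, at the cost $O(\|X_\eta B\varphi\|)$.

The operator $\chi$ moves momenta by at most $d/M$. After the deletion, only momenta with $|p|\le d/M$ or $|p|\ge\eta/2$ contribute to the inner product. For these, \eqref{eq:sigma} gives
\[
|\sigma(p)|\ll d/\Lambda+\Lambda N^{-\varepsilon/2}\ll\delta .\qedhere
\]
\end{proof}

\subsection{Summing the errors}

Let $\Delta_L=\sum_{t<L}(B^{-t}E_mB^t-E_{mD^t})$ and let $\varphi$ be a unit vector. We have $\|(E_m-O_0)w\|\le\|Z_{2\Lambda}w\|$ for every $w$. Also, $\|\sum_{t<L}(E_{mD^t}-O_t)\|\ll_\Lambda\sqrt k$ by Lemma \ref{lem:lac}. Combining these with \eqref{eq:tel}, Lemmas \ref{lem:lac} and \ref{lem:dif}, and Cauchy--Schwarz in $t$, we get
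\[
\frac{|\ip{\Delta_L\varphi}{\varphi}|}k\le C\Big(\delta+\omega(Y_\delta)^{1/2}+\omega(X_\eta)^{1/2}+\omega(Z_{2\Lambda})^{1/2}\Big)+C_\Lambda\Big(k^{-1/2}+k^{1/2}\omega(X_\eta)\Big).
\]
Lemma \ref{lem:holes} gives $\omega(X_\eta)\ll(\varepsilon k)^{-3/4}$ and $\omega(Y_\delta)\ll(\log\Lambda)^{-3/4}$. Lemma \ref{lem:low} gives $\omega(Z_{2\Lambda})\to0$. The norm of an operator is at most twice its numerical radius, and each term of $\Delta_L$ has norm at most $2$. Hence
\[
\limsup_{N\to\infty}\ \max_{L\le k}\frac{\|\Delta_L\|}k\le C(\log\Lambda)^{-3/8}+2\varepsilon .
\]
Letting $\Lambda\to\infty$ and $\varepsilon\to0$ proves Theorem \ref{th:egorov}. \qed

\section{The proof of Theorem \ref{th:entropy}}\label{sec:p2}

\subsection{Invariance}

By Lemma \ref{lem:holes}, $\mu$ gives no mass to $\Gamma\times\T$ or to $\T\times\Gamma$. By Lemmas \ref{lem:holes} and \ref{lem:low}, for every fixed $\Lambda\ge1$,
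\begin{equation}\label{eq:small}
\|X_{\Lambda/N}\psi\|+\|Z_\Lambda\psi\|\to0 .
\end{equation}

\begin{lemma}\label{lem:inv}
Let $g\in C_c(0,1)$ and $h\in C^\infty[0,1]$. Regard $h$ as a function on $\T=[0,1)$, possibly with a jump at $0$. Then for $0\le a<D$,
\[
\ip{g(\q)h^{[a]}(\p)\psi}{\psi}-\ip{g^{[a]}(\q)h(\p)\psi}{\psi}\to0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:small}, replacing $h$ by $\tilde h(p)=h(p)(1-\zeta(N|p|/\Lambda))$ changes both terms by $o(1)$. By \eqref{eq:shift} and \eqref{eq:small},
\[
\big\|\big(B^{-1}f(\q)-f(D\q)B^{-1}\big)\tilde h^{[a]}(\p)\psi\big\|\to0
\]
for every trigonometric polynomial $f$, and hence for $f=g$. Since $\psi$ is an eigenvector, \eqref{eq:block} now gives
\[
\ip{g(\q)\tilde h^{[a]}(\p)\psi}{\psi}=\ip{R_a^*g(\q_M)\tilde h(\p_M)R_a\psi}{\psi}+o(1).
\]
There is a $c>0$, depending on the support of $g$, such that $R_a^*g(\q_M)T_z^MR_a=g^{[a]}(\q)T_z$ for $|z|\le cN$ and large $N$. The function $\tilde h$ is smooth on $\T$ and $\|\tilde h''\|_{L^1}\ll1+N/\Lambda$. So its Fourier coefficients with $|z|>cN$ have absolute sum $O(1/N+1/\Lambda)$. The upper limit of the modulus of the difference in the statement is therefore $O(1/\Lambda)$, and $\Lambda$ is arbitrary.
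\end{proof}

Take first $h\in C_c^\infty(0,1)$. The lemma then says that $b$ carries the restriction of $\mu$ to $(\frac aD,\frac{a+1}D)\times(0,1)$ to its restriction to $(0,1)\times(\frac aD,\frac{a+1}D)$. Thus the restriction of $\mu$ to $(0,1)^2$ is invariant.

Next let $g\in C_c(0,1)$ with $0\le g\le1$. For $p\in[0,1)$ and $t\ge1$, write
\[
\zeta(8D^t|p|)=\zeta(8D^tp)+\zeta(8D^t(1-p)).
\]
Apply Lemma \ref{lem:inv} $t$ times to each summand, with $a=0$ for the first and $a=D-1$ for the second. This replaces $g$ by continuous functions bounded by $1$ and supported in $\{0<|q|<D^{-t}\}$. By Cauchy--Schwarz,
\[
\int g(q)\zeta(8D^t|p|)\,d\mu\le2\,\mu\big(0<|q|<D^{-t}\big)^{1/2}.
\]
Letting $t\to\infty$ gives $\mu((0,1)\times\{0\})=0$. By \eqref{eq:rev}, the vectors $J\psi$ satisfy \ref{A2} with the two coordinates of $\mu$ exchanged, so $\mu(\{0\}\times(0,1))=0$ as well. The only remaining point is the origin, which is fixed. Hence $\mu$ is invariant.

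\subsection{The entropy bound}

As in \cite{ANwalsh}, we use the entropic uncertainty principle. Let
\[
\rho_N=\sum_x|\psi(x)|^2\delta_{q_x},\qquad\rho_N'=\sum_n|F_N\psi(n)|^2\delta_{p_n}.
\]
All entries of the unitary matrix $F_N$ have modulus $N^{-1/2}$. By \cite{MU}, the Shannon entropies of these measures therefore satisfy
\begin{equation}\label{eq:MU}
H(\rho_N)+H(\rho_N')\ge\log N\ge k\log D .
\end{equation}
Let $\nu$ and $\nu'$ be the $q$- and $p$-marginals of $\mu$. They are $\tau$-invariant and, being factors, have entropy at most $h_{KS}(\mu,b)$. Evaluating Theorem \ref{th:egorov} on $\psi$ gives the weak convergence
\[
\bar\rho_N:=\frac1k\sum_{t<k}\tau^t_*\rho_N\to\nu .
\]

Choose a finite partition $\mathcal P$ of $\T$ into arcs shorter than $1/(2D)$ whose endpoints are not atoms of $\nu$. Put $\mathcal P^r=\bigvee_{t<r}\tau^{-t}\mathcal P$. Each element of $\mathcal P^k$ has diameter at most $D^{-k}$, so it contains $O(1)$ of the points $q_x$. Thus $H(\rho_N)\le H_{\rho_N}(\mathcal P^k)+O(1)$. Misiurewicz's inequality \cite[proof of Theorem 8.6]{Wa}, which does not require $\rho_N$ to be invariant, states that
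\[
\frac1kH_{\rho_N}(\mathcal P^k)\le\frac1rH_{\bar\rho_N}(\mathcal P^r)+\frac{2r}k\log\#\mathcal P,\qquad1<r<k .
\]
The elements of $\mathcal P^r$ have $\nu$-null boundaries. Letting $N\to\infty$ and then $r\to\infty$, we get
\[
\limsup_{N\to\infty} H(\rho_N)/k\le h_{KS}(\nu,\tau)\le h_{KS}(\mu,b).
\]
The second estimate of Theorem \ref{th:egorov} gives the same bound for $\rho'_N$. With \eqref{eq:MU}, this proves Theorem \ref{th:entropy}. \qed

\section{The proof of Theorem \ref{th:leb}}\label{sec:p3}

\subsection{An orthogonality lemma}

Under \ref{A3}, a state cannot deviate from equidistribution both at fine scales of position and at fine scales of momentum. For an interval of integers $I$, write
\[
g_I=\frac1{|I|}\sum_{t\in I}g\circ\tau^t .
\]

\begin{lemma}\label{lem:orth}
Assume \ref{A3}. Let $I=I_N\subset[k/2,k)$ be intervals of integers with $\liminf|I|/k>0$. If $g,h\in C(\T)$ have zero integral, then $\|g_I(\q)h_I(\p)\|\to0$.
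\end{lemma}

\begin{proof}
We first note that for every integer $c\ne0$,
\begin{equation}\label{eq:weyl}
\max_{t\in I}\Big|\frac1{|I|}\sum_{s\in I}e(cD^{s+t}/N)\Big|\to0 .
\end{equation}
Indeed, $t+I\subset[k,2k)$ for $t\in I$. So for any choice of $t=t_N$, every limit of the empirical measures of $(D^{s+t}/N)_{s\in I}$ is $\tau$-invariant and, by \ref{A3}, bounded by a multiple of the Lebesgue measure. By ergodicity it is the Lebesgue measure.

By approximation we may take $g(q)=e(mq)$ and $h(p)=e(lp)$ with $ml\ne0$. The relation $e(m\q)e(l\p)=e(-ml/N)e(l\p)e(m\q)$ holds for all integers $m,l$, and it gives
\[
g_I(\q)\,e(lD^t\p)=e(lD^t\p)\,f_t(\q),\qquad f_t(q)=\frac1{|I|}\sum_{s\in I}e(-mlD^{s+t}/N)\,e(mD^sq).
\]
Fix $r$, and let $I'\subset I$ consist of $r$ consecutive integers. Consider the $r$ vectors $(e(mlD^{s+t}/N))_{s\in I}$, $t\in I'$, with the normalized inner product. Apply \eqref{eq:weyl} with $c=ml(D^j-1)$, $1\le j<r$. It shows that their Gram matrix tends to the identity, uniformly in $I'$. By Bessel's inequality, $\sum_{t\in I'}|f_t(q)|^2\le1+o(1)$ uniformly in $q$. For a unit vector $\varphi$ we conclude that
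\[
\Big\|g_I(\q)\sum_{t\in I'}e(lD^t\p)\varphi\Big\|\le\sum_{t\in I'}\|f_t(\q)\varphi\|\le(1+o(1))\sqrt r .
\]
Split $I$ into such blocks and fewer than $r$ further points. This gives $\limsup\|g_I(\q)h_I(\p)\|\le r^{-1/2}$, and $r$ is arbitrary.
\end{proof}

\subsection{The weight of the singular part}

Let $1-w$ be the weight of the Lebesgue measure in the ergodic decomposition of $\mu$. We have to show that $w\le\frac13$.

Let $\mathcal N\subset\T$ be the Lebesgue null set of points that are not normal in base $D$. A $b$-invariant measure is determined by either of its marginals, because every $D$-adic rectangle is an iterate of a vertical strip and also of a horizontal strip. So an ergodic component other than $\Leb$ has ergodic marginals different from the Lebesgue measure. By Birkhoff's theorem, both are carried by $\mathcal N$. Thus
\[
1_{\mathcal N}(q)=1_{\mathcal N}(p)\quad\mu\text{-almost everywhere},\qquad\nu(\mathcal N)=w .
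\]
Fix $\varepsilon\in(0,1)$ and choose a continuous $G:\T\to[0,1]$ with
\[
\int|G-1_{\mathcal N}|\,d(\nu+\nu'+\Leb)\le\varepsilon^2 .
\]
Put $v=G(\q)\psi$ and $v'=G(\p)\psi$. By \ref{A2},
\[
\lim\|v-v'\|=\|G(q)-G(p)\|_{L^2(\mu)}\le2\varepsilon .
\]

Let $U$ be the unimodular multiple of $B$ with $U\psi=\psi$. Define the rescaled spectral measure $\gamma_N$ on $(-\pi k,\pi k]$ by
\[
\ip{U^tv}{v}=\int e^{i\xi t/k}\,d\gamma_N(\xi),\qquad t\in\Z .
\]
Its total mass is $\|v\|^2$, and its atom at $0$ is at least $|\ip{v}{\psi}|^2$. Along a subsequence, $\gamma_N$ converges vaguely to a measure $\gamma$ on $\R$, and
\begin{equation}\label{eq:gamma}
\gamma(\R)\le\nu(G),\qquad\gamma(\{0\})\ge\nu(G)^2 .
\end{equation}
The function $\hat\gamma(\beta)=\int e^{i\beta\xi}\,d\gamma(\xi)$ is continuous. We claim that
\begin{equation}\label{eq:gap}
|\hat\gamma(\beta)|\le4\varepsilon,\qquad1\le\beta\le2 .
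\end{equation}

Take $\beta\in[1,2)$ and $0<\alpha<1-\beta/2$. Let $I$ consist of $\lfloor\alpha k\rfloor$ consecutive integers starting at $\lceil\beta k/2\rceil$. Theorem \ref{th:egorov}, used for two values of $L$, gives
\[
G_I(\q)\psi=\frac1{|I|}\sum_{s\in I}U^{-s}v+o(1),\qquad G_I(\p)\psi=\frac1{|I|}\sum_{t\in I}U^tv'+o(1).
\]
Since $\int G\le\varepsilon^2$, Lemma \ref{lem:orth} applied to $G-\int G$ gives $\limsup\|G_I(\q)G_I(\p)\|\le2\varepsilon^2$. Take the inner product of the two vectors above and replace $v'$ by $v$. This yields
\[
\limsup_{N\to\infty}\Big|\int\Big(\frac1{|I|}\sum_{t\in I}e^{i\xi t/k}\Big)^2d\gamma_N(\xi)\Big|\le2\varepsilon^2+2\varepsilon\le4\varepsilon .
\]
The integrand converges locally uniformly, and it is $O((\alpha\xi)^{-2})$ on $(-\pi k,\pi k]$. So we may pass to the vague limit:
\[
\Big|\frac1{\alpha^2}\int_0^\alpha\!\!\int_0^\alpha\hat\gamma(\beta+s+t)\,ds\,dt\Big|\le4\varepsilon .
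\]
Letting $\alpha\to0$ proves \eqref{eq:gap} for $\beta<2$, and continuity gives it for $\beta=2$.

By \eqref{eq:gamma} and \eqref{eq:gap},
\[
9\nu(G)^2\le\int|1+e^{i\xi}+e^{2i\xi}|^2\,d\gamma
=3\gamma(\R)+4\operatorname{Re}\hat\gamma(1)+2\operatorname{Re}\hat\gamma(2)\le3\nu(G)+24\varepsilon .
\]
Since $|\nu(G)-w|\le\varepsilon^2$, letting $\varepsilon\to0$ gives $9w^2\le3w$. Hence $w\le\frac13$ and $\mu\ge\frac23\Leb$. The entropy bound follows because entropy is affine.

\subsection{The density of the admissible dimensions}

For $c\ge1$ put $\Sigma_{c,k}(q)=\frac1k\sum_{t<k}e(cD^tq)$. By Weyl's criterion, \ref{A3} is equivalent to
\[
Q(N):=\sum_{c\ge1}2^{-c}\,|\Sigma_{c,k}(D^k/N)|^2\to0 .
\]
For $D^k\le N<D^{k+1}$, the intervals $(D^k/(N+1),D^k/N]$ are disjoint subsets of $(0,1]$, with lengths between $D^{-k-2}$ and $D^{-k}$. On each of them, $\Sigma_{c,k}$ varies by $O(c/k)$. Since $\int_0^1|\Sigma_{c,k}|^2=1/k$,
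\[
\sum_{D^k\le N<D^{k+1}}|\Sigma_{c,k}(D^k/N)|^2\ll_cD^k/k .
\]
So the Ces\`aro means of $Q$ tend to zero, and $Q(N)\to0$ along a set of integers of density one. The multiples of $D$ in this set have density one among all multiples of $D$. This completes the proof of Theorem \ref{th:leb}. \qed

\section{Examples}\label{sec:ex}

Sequences satisfying \ref{A3} can be written down explicitly. Let $\xi\in(1/D,1)$ be normal in base $D$, for instance Champernowne's number, and put
\[
N_k=D\lfloor D^{k-1}/\xi\rfloor .
\]
For large $k$, the Ehrenfest time of $N_k$ is $k$, and $D^k/N_k=\xi+O(D^{-k})$. Hence
\[
\Sigma_{c,k}(D^k/N_k)=\Sigma_{c,k}(\xi)+O(c/k)\to0 .
\]
Along $N_k$, periodic orbits carry at most a third of any semiclassical measure. Moreover, the only ergodic measure that can occur as a limit is the Lebesgue measure. In particular, the singular limits of the Walsh model found in \cite{ANwalsh} cannot occur.

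The sequence $N=D^k$ does not satisfy \ref{A3}, since $D^t/N$ is an integer for $t\ge k$. For $D=2$, these are the dimensions in which the multifractal eigenvectors of \cite{ML} were observed. Theorem \ref{th:entropy} still applies to them, so all their limits are invariant and have entropy at least $\frac12\log2$.

\section{Conclusions and questions}\label{sec:con}

After averaging over the Ehrenfest time, diffraction at the discontinuities of the baker's map does not affect position or momentum observables, whatever the state. This gives the half-entropy bound in all dimensions, and a Lebesgue component of weight at least $\frac23$ in almost all of them.

We have not proved quantum unique ergodicity. The constant $\frac23$ comes from the range $1\le\beta\le2$ in \eqref{eq:gap}, and that range alone cannot give more. Indeed, the $3$-periodic extension of $1_{[0,1]}$ has mean $\frac13$, and its autocorrelation vanishes on $[1,2]$.

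\begin{question}
Under \ref{A0}--\ref{A3}, is $\mu$ always the Lebesgue measure?
\end{question}

The bound of Theorem \ref{th:entropy} is attained in the Walsh model. We do not know whether it is attained here.

\begin{question}
Is there a semiclassical measure with entropy exactly $\frac12\log D$, for instance along $N=D^k$?
\end{question}

\end{document}
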